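# Quantitative bi-Lipschitz embeddings under a lower Ricci curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded subsets of noncollapsed spaces with Ricci curvature bounded below embed bi-Lipschitzly into Euclidean space with uniform distortion. This proves a conjecture of Eriksson-Bique. The dimension of the target can be chosen to depend only on the dimension of the space. We also show that the volume hypothesis cannot be removed: there is a complete manifold of nonnegative Ricci curvature with no bi-Lipschitz embedding into Hilbert space.

## 1 Introduction

### 1.1 Statement of results

Which curvature conditions force a space to be a bi-Lipschitz copy of a subset of Euclidean space? We are interested in answers that are uniform over a class of spaces.

**Definition 1.1.** The *distortion* of an injective map $F$ between metric spaces is $\operatorname{Lip}(F)\operatorname{Lip}(F^{-1})$. An *embedding* is a map of finite distortion.

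Eriksson-Bique [EB, Theorem 1.3] proved that a set of diameter at most $D$ in a complete $n$-manifold with sectional curvature $|K|\le1$ embeds into Euclidean space, with dimension and distortion bounded in terms of $n$ and $D$. Zolotov [Zo] removed the upper curvature bound. Conjecture 1.11 of [EB] asserts that a lower Ricci bound suffices if some unit ball has volume at least $v$, with bounds depending on $n,D,v$. We prove this in a stronger form.

Throughout, $n\ge2$, and $|B|$ denotes volume. The letters $c,C$ denote positive constants depending only on $n$, unless stated otherwise.

**Theorem 1.2.** *Let $X$ be a complete $n$-manifold with $\operatorname{Ric}\ge-(n-1)$, or more generally an $\mathrm{RCD}(-(n-1),n)$ space with measure $\mathcal H^n$. Let $A\subset X$ have diameter at most $D$. Suppose that $|B(p,1)|\ge v$ for some $p\in A$, where $0<v\le1$. Then for every integer $m\ge1$, the set $A$ embeds into $\mathbb R^N$ with*
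$$N\le Cm\qquad\text{and distortion at most}\qquad C\sqrt m\;e^{CD}\,v^{-C/m}.$$

For $m=1$ the target dimension is independent of $D$ and $v$. For $m=\lceil\log(2/v)\rceil$ the distortion is at most $Ce^{CD}\sqrt{\log(2/v)}$. The theorem covers noncollapsed Ricci limits, including their singular sets, and Riemannian orbifolds [GKMS]. Rescaling large balls and applying Arzelà–Ascoli gives a global statement.

**Corollary 1.3.** *A complete $n$-manifold with $\operatorname{Ric}\ge0$ and $|B(p,r)|\ge vr^n$ for all $r$, where $0<v\le1$, embeds into $\mathbb R^{N(n)}$ with distortion at most $Cv^{-C}$.*

The results of [EB] and [Zo] need no volume bound. Under a Ricci bound it is necessary.

**Theorem 1.4.** *Let $n\ge13$.*

1. *There is a complete metric on $\mathbb R^n$ with $\operatorname{Ric}\ge0$ that admits no embedding into Hilbert space.*
2. *For all small $v>0$ there is a complete $n$-manifold with $\operatorname{Ric}\ge0$ and a unit ball of volume at least $v$, such that every embedding of this ball into Hilbert space has distortion at least $c(\log\frac1v)^{1/4}$.*

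### 1.2 Outline of method

Let $\rho_x=d(x,\cdot)^2/2$. The size of $\Delta\rho_x-n$ at scale $r$ is controlled by the drop of the volume ratio at $x$. These drops are summable over dyadic scales at every point. Their square roots need not be, and neither need their suprema over balls. We therefore need errors that are *linear* in the drop and are evaluated *at individual points*.

We first show that $|\nabla(\rho_x-\rho_y)|^2$ is constant in $L^1$ up to such an error. This yields charts that agree up to rigid motions, with an error at $y$ bounded by the drop at $y$. A sewing lemma turns these charts into an embedding of any set on which the total drop is small. Finally, we cut the range of the logarithmic volume ratio into short intervals and combine the resulting maps.

### 1.3 Previous work

Colding and Naber [CN] considered the almost Euclidean part of a noncollapsed Ricci limit. They embed it into $L^2$ by distance functions and then project to a finite-dimensional subspace, with no bound on its dimension. In general a doubling subset of Hilbert space need not embed into any Euclidean space [O2].

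The preprint [O1] constructs bi-Lipschitz charts near regular points of noncollapsed RCD spaces. It is the closest analytic work: it also uses a pointwise summable two-center estimate and radial transport. It works with harmonic coordinates on almost Euclidean balls, and so does not treat arbitrary singularities. We do not use its results.

Comparing $\Delta\rho_x$ with $n$ goes back to Cheeger and Colding [CC], and sharp $L^2$ Hessian estimates for cone splitting are due to Cheeger, Jiang and Naber [CJN]. Our sewing lemma is in the spirit of Reifenberg constructions [DT] and Hairer's reconstruction theorem [Ha]. The finite rank argument resembles Kleiner's [Kl]. The last step adapts the coloring and Whitney arguments of Assouad [As], Seo [Se] and Zolotov [Zo].

The metrics in Theorem 1.4 are variants of those of Wei [We] and Pan [Pa]. The obstruction is a form of the Heisenberg inequalities in [ANT, LN].

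### 1.4 Open problems

For $n\ge13$, the worst Euclidean distortion of a unit ball of volume at least $v$ lies between $c(\log\frac1v)^{1/4}$ and $C(\log\frac1v)^{1/2}$ as $v\to0$. We do not determine the exponent. We also do not know whether the volume hypothesis is needed in low dimensions, or under a two-sided Ricci bound.

### 1.5 Outline

Section 2 proves Theorem 1.4. Section 3 collects tools, and Section 4 proves Theorem 1.2. The splitting estimate is proved in the appendix.

## 2 A key example

**Proof of Theorem 1.4.** By taking products with Euclidean space, we may assume $n=13$. Let $\mathbb H=\mathbb R^3$ be the Heisenberg group, with left-invariant fields $e_1=\partial_x$, $e_2=\partial_y+x\partial_z$ and $e_3=\partial_z$.

Put $q=1+r^2$. Let $\delta(r)$ be either a constant $\delta_0\le1/100$ or the function $(1000+\log q)^{-3/4}$. Set
$$h=rq^{-1/4},\qquad a=\exp\Big(-\int_0^r\frac{\delta(s)^2s}{1+s^2}\,ds\Big),\qquad b=\delta a^2q^{-1/2}.$$
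On $\mathbb R^{10}\times\mathbb H$ consider the smooth complete metric
$$dr^2+h^2g_{S^9}+a^2(dx^2+dy^2)+b^2(dz-x\,dy)^2 .$$

*Curvature.* By symmetry, Ricci is diagonal in the natural frame. With $W=h^9a^2b$, its eigenvalues are
$$\begin{aligned}
\partial_r&:\ -9h''/h-2a''/a-b''/b,\\
S^9&:\ -h''/h+8(1-h'^2)/h^2-(h'/h)(2a'/a+b'/b),\\
e_1,e_2&:\ -b^2/(2a^4)-W^{-1}(Wa'/a)',\\
e_3&:\ b^2/(2a^4)-W^{-1}(Wb'/b)'.
\end{aligned}$$
Write $a'/a=-\alpha r/q$ and $b'/b=-\beta r/q$. Then $\alpha=\delta^2\le1/100$, $1\le\beta\le1.03$, $|r\alpha'|\le\alpha/10$ and $|r\beta'|\le\beta/10$. Also $0<h'\le1$ and $rh'/h\ge1/2$, and
$$-\frac{h''}h=\frac{6+r^2}{4q^2}\ge\frac1{4q},\qquad \frac{a''}a\le\frac{\alpha^2+1.1\alpha}q,\qquad\frac{b''}b\le\frac{\beta^2+1.1\beta}q.$$
So the first two eigenvalues are positive. Next,
$$qW^{-1}(Wr/q)'\ge-1+\tfrac92-2\alpha-\beta\ge2.$$
Hence $-W^{-1}(Wa'/a)'\ge\alpha/q$ and $-W^{-1}(Wb'/b)'>0$. Since $b^2/a^4=\alpha/q$, the remaining eigenvalues are positive.

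*Distances.* Fix $R\ge2$ with $a(R)\ge1/3$. We identify $\mathbb H$ with $\{0\}\times\mathbb H$ and denote its identity by $o$. Let $1\le t\le R^2$. A path of length $\lambda\le\sqrt t$ from $o$ to $(0,0,t)$ stays where $a\ge1/3$ and $b\ge\delta(\sqrt t)/(9(1+\lambda))$. Therefore
$$t\le9\lambda(1+\lambda)/\delta(\sqrt t)+9\lambda^2.$$
By left invariance, at every point of $\mathbb H$,
$$d\big((x,y,z),(x,y,z+t)\big)^2\ge t\,\delta(\sqrt t)/36-1.\tag{2.1}$$

*The obstruction.* Every compactly supported Lipschitz map $G$ from $\mathbb H$ to Hilbert space satisfies
$$\int_0^\infty\!\!\int_{\mathbb H}|G(x,y,z+t)-G(x,y,z)|^2\,\frac{dt}{t^2}\le\pi\int_{\mathbb H}\big(|e_1G|^2+|e_2G|^2\big).\tag{2.2}$$
Indeed, after a Fourier transform in $z$ the left side is $\pi\int|\xi||\hat G|^2$. The relation $[\partial_x,\partial_y+ix\xi]=i\xi$ gives $|\xi|\|\hat G\|^2\le2\|\partial_x\hat G\|\,\|(\partial_y+ix\xi)\hat G\|$ in $L^2(dx\,dy)$.

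Let $Q_R=\{|x|,|y|\le R,\ |z|\le R^2\}$. Horizontal paths show that $Q_{3R}\subset B(o,C_0R)$ for an absolute constant $C_0$. Suppose $F$ is noncontracting and $L$-Lipschitz on this ball, with $F(o)=0$. Choose a cutoff $\chi$ equal to $1$ on $Q_{2R}$ and supported in $Q_{3R}$, with $|e_1\chi|+|e_2\chi|\le C/R$.

For $G=\chi F$, the right side of (2.2) is at most $CL^2R^4$. Restrict the left side to $Q_R$ and $1\le t\le R^2$, and use (2.1) and $L\ge1$. We get
$$L^2\ge c\int_1^R\delta(s)\,\frac{ds}s .$$

For the logarithmic profile, $a\ge1/3$ everywhere and this integral diverges as $R\to\infty$. This proves (1).

For the constant profile take $R=\exp(\delta_0^{-2})$. Then $a(R)\ge1/3$ and $L^2\ge c/\delta_0$. Since $|B(o,1)|\ge c\delta_0$, rescaling $B(o,C_0R)$ to unit radius gives a ball of volume at least $\exp(-C\delta_0^{-2})$. This proves (2). ∎

## 3 Frequently used results

### 3.1 Embedding lemmas

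Let $Y$ be a finite metric space with doubling constant at most $C_0$. Let $r_0\ge\operatorname{diam}Y$ and $r_k=2^{-k}r_0$. Choose maximal sets $\mathcal N_k\subset Y$ with mutual distances greater than $r_k$, and regard them as disjoint index sets. For $a\in\mathcal N_k$ put $Y_a=\{y:d(y,a)\le3r_k\}$.

**Lemma 3.1 (Sewing lemma).** *Suppose that maps $u_a:Y_a\to\mathbb R^K$ and functions $\epsilon_k:Y\to[0,\infty)$ satisfy the following.*

1. *If $a\in\mathcal N_k$, $y,y'\in Y_a$ and $r_{k+1}<d(y,y')\le r_k$, then $r_k/C_0\le|u_a(y)-u_a(y')|\le C_0r_k$.*
2. *For $a\in\mathcal N_k$ and $b\in\mathcal N_{k+1}$ there are $I_{ab}\in O(K)$ and $\xi_{ab}\in\mathbb R^K$ such that $\delta_{ab}=u_a-I_{ab}u_b-\xi_{ab}$ satisfies $|\delta_{ab}(y)|\le r_k\epsilon_k(y)$ on $Y_a\cap Y_b$.*
3. *$\sum_k\epsilon_k(y)\le\eta_0$ for every $y$.*

*If $\eta_0$ is small in terms of $C_0$ and $K$, then $Y$ embeds into Euclidean space with dimension and distortion bounded in terms of $C_0$ and $K$.*

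**Proof.** Here constants depend on $C_0$ and $K$. Normalizing the functions $(2-d(\cdot,a)/r_k)_+$ gives $C/r_k$-Lipschitz functions $\chi_a$ with $\sum_{a\in\mathcal N_k}\chi_a^2=1$.

Color each $\mathcal N_k$ with boundedly many colors, so that points of equal color are more than $4r_k$ apart. Let $\mathbb R^M$ have one block $\mathbb R^K$ for each color and each parity of $k$. Let $\iota_a:\mathbb R^K\to\mathbb R^M$ be the inclusion of the block of $a$.

For $x\in Y$ define a function on the closed ball of radius $r_k$ about $x$, and a skew-symmetric matrix, by
$$U_k^x=\sum_{a\in\mathcal N_k}\chi_a(x)\iota_au_a,\qquad S_k(x)=\sum_{a,b}\chi_a(x)\chi_b(x)\big(\iota_aI_{ab}\iota_b^T-\iota_bI_{ab}^T\iota_a^T\big).$$
Here and below $a\in\mathcal N_k$ and $b\in\mathcal N_{k+1}$ in double sums. The indices that are active at $x$ use different blocks. Hence, modulo constant functions and with coefficients evaluated at $x$,
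$$S_kU_{k+1}^x-U_k^x=-\sum_{a,b}\chi_a\chi_b^2\,\iota_a\delta_{ab},\qquad S_kU_k^x+U_{k+1}^x=-\sum_{a,b}\chi_a^2\chi_b\,\iota_bI_{ab}^T\delta_{ab}.$$

Let $R_k=-\exp(-\pi S_k/2)$, which is orthogonal. Integrate the derivative of $e^{\theta S_k}(\cos\theta\,U^x_{k+1}-\sin\theta\,U^x_k)$ over $0\le\theta\le\pi/2$. This gives, modulo constants,
$$R_kU_{k+1}^x-U_k^x=\sum_{a,b}\chi_a\chi_bT_{ab}\delta_{ab},\qquad T_{ab}=R_k\int_0^{\pi/2}\!e^{\theta S_k}\big(\chi_b\cos\theta\,\iota_a-\chi_a\sin\theta\,\iota_bI_{ab}^T\big)\,d\theta .$$

Put $O_0=I$ and $O_{k+1}=O_kR_k$. These matrices are orthogonal, so $\operatorname{Lip}(O_k)\le\sum_{j<k}C/r_j\le C/r_k$. Thus $W_{ab}=\chi_a\chi_bO_kT_{ab}$ is bounded and $C/r_k$-Lipschitz. With $G_k^x=O_k(x)U_k^x$ we have
$$G_{k+1}^x-G_k^x=\sum_{a,b}W_{ab}(x)\,\delta_{ab}\quad\text{modulo constants}.\tag{3.1}$$

The set $\mathcal N_0$ is a single point $a_0$. Define
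$$F(y)=\iota_{a_0}u_{a_0}(y)+\sum_k\sum_{a,b}W_{ab}(y)\delta_{ab}(y).$$
At each point, boundedly many terms of each level are nonzero.

Let $r_{l+1}<d=d(x,y)\le r_l$. The levels $k\ge l$ contribute at most $C\eta_0d$ to $F(y)-F(x)$. If $k<l$ and $W_{ab}$ is nonzero at $x$ or $y$, then $x,y\in Y_a\cap Y_b$, and
$$\big|W_{ab}(y)\delta_{ab}(y)-W_{ab}(x)\delta_{ab}(x)-W_{ab}(x)\big(\delta_{ab}(y)-\delta_{ab}(x)\big)\big|\le Cd\,\epsilon_k(y).$$
Summing and telescoping with (3.1), we find that $F(y)-F(x)$ is within $C\eta_0d$ of $G_l^x(y)-G_l^x(x)$. Finally,
$$|G_l^x(y)-G_l^x(x)|^2=\sum_{a\in\mathcal N_l}\chi_a(x)^2|u_a(y)-u_a(x)|^2,$$
which is comparable to $d^2$ by (1). ∎

The rotations $I_{ab}$ will come from the next lemma.

**Lemma 3.2.** *Let $\mathcal E$ be a norm on a finite-dimensional space. Let $u,u'$ be linear maps from this space to $\mathbb R^K$ with $\big||u\zeta|-|u'\zeta|\big|\le\mathcal E(\zeta)$ for all $\zeta$. Then some $I\in O(K)$ satisfies $|u\zeta-Iu'\zeta|\le C(K)\mathcal E(\zeta)$ for all $\zeta$.*

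**Proof.** Passing to the quotient by $\ker u\cap\ker u'$, we may assume that the dimension is at most $2K$. By John's theorem we may then assume that $\mathcal E$ is Euclidean. Choose an orthonormal basis $\zeta_i$ such that the vectors $u\zeta_i$ are orthogonal, with lengths $\sigma_1\ge\sigma_2\ge\cdots$.

Consider the indices for which $\sigma_i$ exceeds a large constant $C(K)$, and put $v_i=u'\zeta_i/\sigma_i$. By polarization, the $(i,j)$ entry of their Gram matrix differs from that of the identity by $O(1/\sigma_j)$ when $i\le j$. Gram–Schmidt therefore gives orthonormal vectors $w_j=v_j+O(1/\sigma_j)$. Choose $I$ with $Iw_j=u\zeta_j/\sigma_j$. Then $|u\zeta_j-Iu'\zeta_j|\le C(K)$ for these indices. For the other indices both $u\zeta_j$ and $u'\zeta_j$ are bounded. ∎

### 3.2 Volume and heat flow

Suppose $\operatorname{Ric}\ge-(n-1)\kappa^2$, where $0<\kappa\le1$. Let $P_t$ be the heat semigroup, with kernel $p_t$, and put $V_x\phi=\langle\nabla\rho_x,\nabla\phi\rangle$. We use the following standard facts.

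- **(R1)** The Bishop–Gromov inequality holds, and $\lim_{r\to0}|B(x,r)|/(\omega_nr^n)\le1$. Moreover $|\nabla\rho_x|^2=2\rho_x$, and $\Delta\rho_x$ is a signed measure with $\Delta\rho_x\le n+n\kappa\,d(x,\cdot)$.
- **(R2)** For $t\le C/\kappa^2$, we have $p_t+\sqrt t\,|\nabla p_t|+t|\Delta p_t|\le C|B(z,\sqrt t)|^{-1}e^{-d(z,z')^2/Ct}$ at $(z,z')$.
- **(R3)** (Bakry–Ledoux [BL]) The following quadratic form is nonnegative almost everywhere:
$$\mathcal G_t(\phi)=e^{2(n-1)\kappa^2t}P_t|\nabla\phi|^2-|\nabla P_t\phi|^2-\tfrac{2t}n(\Delta P_t\phi)^2 .$$

In the RCD setting, (R1) is in [Gi, DG], (R2) in [JLZ, St], and (R3) in [EKS]. We apply (R3) and integrate by parts for unbounded functions; cutoffs and the Gaussian decay justify this. Measures are only paired with continuous functions.

Take $\kappa=1$ and define
$$\Theta(x,r)=\log\frac{\omega_nr^n}{|B(x,r)|}+2nr,\qquad\mu(x,r)=\frac{|\Delta\rho_x-n|(B(x,r))}{|B(x,r)|}.$$
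Radial test functions give $\Delta\rho_x(B(x,r))=r\partial_r|B(x,r)|$ for almost every $r$. By (R1), it follows that
$$\mu(x,r)\le r\partial_r\Theta(x,r)\le n+2nr$$
for almost every $r$. So $\Theta$ is nonnegative and nondecreasing in $r$. By doubling,
$$\mu(x,t)\le C\big(\Theta(x,16t)-\Theta(x,8t)\big)\le C\qquad(t\le2).\tag{3.2}$$
Our errors will be measured by
$$E(x,r)=r^{1/4}+\sup_{r\le t\le1}(r/t)^{1/4}\mu(x,t),\qquad0<r\le1.$$
This function is bounded, and $E(x,r/2)$ is comparable to $E(x,r)$.

Now rescale so that $r$ becomes the unit length. Then $\kappa=r$, and we keep $E(\cdot,r)$ for its value before rescaling. Fix $x$ and put $s=d(x,\cdot)$. Let $\nu_L$ be the probability measure with density proportional to $e^{-\rho_x/L^2}$, and let $\|g\|_L=\int|g|\,d\nu_L$. If $g$ is a measure, we integrate this density against $|g|$.

For $1\le R\le C/\kappa$ we write

- $g=O_R(\alpha)$ if $\|g\|_{\Lambda R}\le C(n,\Lambda)\alpha$ for every $\Lambda\ge1$;
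- $g=O_R^\infty(\alpha)$ if $|g|\le C(n,\Lambda)\,\alpha\,e^{(s/\Lambda R)^2}$ for every $\Lambda\ge1$.

Neither notion changes if $x$ moves a bounded distance. The following rules come from (R2), Bishop–Gromov, Fubini and the inequality $s(z')^2\le2s(z)^2+2d(z,z')^2$.

- **(H1)** $O_R^\infty(\alpha)$ implies $O_R(\alpha)$, and $O_R^\infty(\alpha)\,O_R(\alpha')=O_R(\alpha\alpha')$.
- **(H2)** For $t\le CR^2$, the operators $P_t$ and $\sqrt t\,\nabla P_t$ preserve both classes.
- **(H3)** For $cR^2\le t\le CR^2$, the operators $P_t$, $R\nabla P_t$ and $R^2\Delta P_t$ map $O_R(\alpha)$ into $O_R^\infty(\alpha)$.

If $d(x,y)\le20$, summing over dyadic balls gives
$$\Delta\rho_y-n=O_R\big(\min\{1,E(y,r)R^{1/4}\}\big),\qquad\kappa R\le CE(y,r)R^{1/4}.\tag{3.3}$$
Finally, let $\bar\phi=\int\phi\,d\nu_L$. Integration by parts gives
$$\int V_x\phi\,d\nu_L=L^2\int\Delta\phi\,d\nu_L=\int\phi\,\big(2\rho_x/L^2-\Delta\rho_x\big)\,d\nu_L,\tag{3.4}$$
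$$L\partial_L\int\phi\,d\nu_L=\int V_x\phi\,d\nu_L+\int(\phi-\bar\phi)(\Delta\rho_x-n)\,d\nu_L.\tag{3.5}$$

## 4 Construction of embeddings

### 4.1 Local charts

Put $f_{xy}=|\nabla(\rho_y-\rho_x)|^2$, so that
$$\langle\nabla\rho_x,\nabla\rho_y\rangle=\rho_x+\rho_y-f_{xy}/2.\tag{4.1}$$
The main analytic estimate is the following. It is proved in the appendix.

**Proposition 4.1 (Linear splitting).** *Rescale so that $r$ is the unit length. If $d(x,y)\le20$, there is a constant $\gamma_{xy}\in[0,C]$ with*
$$f_{xy}=\gamma_{xy}+O_1\big(E(x,r)+E(y,r)\big).$$

**Proposition 4.2.** *There is $K=K(n)$ with the following property. To every $r\le1$ and every finite $Z\subset X$ of diameter at most $6r$, one can assign a map $u_{Z,r}:Z\to\mathbb R^K$ such that:*

1. *If $y,y'\in Z$, $r/2\le d(y,y')\le r$ and $E(y,r)+E(y',r)\le c$, then $cr\le|u_{Z,r}(y)-u_{Z,r}(y')|\le Cr$.*
2. *If $Z'$ is finite with diameter at most $3r$, there are $I\in O(K)$ and $\xi\in\mathbb R^K$ such that*
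$$|u_{Z,r}(y)-Iu_{Z',r/2}(y)-\xi|\le Cr\,E(y,r)\qquad(y\in Z\cap Z').$$

**Proof.** Rescale so that $r$ is the unit length, and write $E(y)=E(y,r)$. Let $x$ minimize $E$ on $Z$. For $\zeta:Z\to\mathbb R$ with sum zero, put
$$g=\sum_y\zeta_y\rho_y,\qquad h=P_1g,\qquad\mathcal E(\zeta)=\sum_y|\zeta_y|E(y),\qquad\|\zeta\|^2=\operatorname{Var}_{\nu_1}(h).$$
Write $\mathcal E=\mathcal E(\zeta)$, $\mathcal M=\|\zeta\|+\mathcal E$ and $|\zeta|_1=\sum|\zeta_y|$. Then $g=O_1^\infty(|\zeta|_1)$ and $\mathcal M\le C|\zeta|_1$. The choice of $x$ gives $E(x)|\zeta|_1\le\mathcal E$.

By (3.3), (4.1) and Proposition 4.1, there is a constant $\beta$ with $|\beta|\le C|\zeta|_1$ such that
$$\Delta g=O_1(\mathcal E),\qquad V_xg=g-\beta+O_1(\mathcal E).\tag{4.2}$$
Since $h-g=\int_0^1P_t\Delta g\,dt$, both $h-g$ and $\nabla(h-g)$ are $O_1(\mathcal E)$.

*Step 1: growth.* By (3.4) and (4.2), $|\int(g-\beta)\,d\nu_1|\le C\mathcal E$. Hence $\|g-\beta\|_1\le C\mathcal M$. Applying (3.5) to $|g-\beta|$ gives
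$$L\partial_L\|g-\beta\|_L\le\|g-\beta\|_L+C(n,\Lambda)\mathcal E\qquad(1\le L\le\Lambda).$$
Using (H3), we conclude that
$$g-\beta=O_1(\mathcal M),\qquad|h-\beta|+|\nabla h|=O_1^\infty(\mathcal M).\tag{4.3}$$

*Step 2: finite rank.* If $h$ is constant on an $\epsilon$-net of $B(x,1/\epsilon)$, then (4.3) and the Gaussian tail give $\|\zeta\|\le C\epsilon\mathcal M$. Fix $\epsilon$ with $C\epsilon\le1/2$. Then $\|\zeta\|\le\mathcal E(\zeta)$ on a subspace of codimension at most $K=K(n)$.

An Auerbach basis of the quotient gives a projection $\pi$ with this subspace as kernel and with $\mathcal E(\pi\zeta)\le K\mathcal E(\zeta)$. The Hilbert seminorm $\|\pi\zeta\|$ has rank at most $K$. So it equals $|u\zeta|$ for a linear map $u$ into $\mathbb R^K$, and
$$\big||u\zeta|-\|\zeta\|\big|\le\|\zeta-\pi\zeta\|\le(K+1)\mathcal E(\zeta).\tag{4.4}$$
Define $u_{Z,r}(y)=u(\mathbf 1_y-\mathbf 1_x)$, multiplied by $r$ in the original units.

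*Step 3: proof of (1).* Take $\zeta=\mathbf 1_y-\mathbf 1_{y'}$. Then $g$ is $C$-Lipschitz on $B(x,10)$, and $g(y')-g(y)=d(y,y')^2\ge1/4$. By doubling, $\|g-\beta\|_1\ge c$. Hence $c\le\mathcal M\le C$, and (4.4) gives (1) when $\mathcal E$ is small.

*Step 4: proof of (2).* Let $x'$ be the base point for $(Z',r/2)$, and let $\zeta$ be supported in $Z\cap Z'$. Then $E(x')|\zeta|_1\le C\mathcal E$, so (4.2) also holds at $x'$, with another constant $\beta$.

In the present units, the seminorm $\|\zeta\|'$ of $(Z',r/2)$ is twice the standard deviation of $P_{1/4}g$ for the weight $e^{-4\rho_{x'}}$. Since $P_{1/4}g-h=O_1^\infty(\mathcal E)$, we may replace $P_{1/4}g$ by $h$ at a cost of $C\mathcal E$.

Let $(\alpha,\alpha')$ run along the segment from $(1,0)$ to $(0,4)$. Put $T=\alpha+\alpha'$ and $Q=\alpha\rho_x+\alpha'\rho_{x'}$. Let $\nu$ be the probability measure proportional to $e^{-Q}$; its density is at most a constant times that of $\nu_2$. Let $\bar h$ and $\mathcal V$ be the mean and variance of $h$ under $\nu$, and put $\phi=(h-\bar h)^2-\mathcal V$. Then $\phi=O_1^\infty(\mathcal M^2)$ and $\int\phi\,d\nu=0$.

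Integration by parts gives
$$\int V_x\phi\,d\nu=\int\phi\,(V_xQ-\Delta\rho_x)\,d\nu .$$
By (4.2) and (4.3), the left side is $2\mathcal V+O(\mathcal M\mathcal E)$. By (4.1) and Proposition 4.1,
$$V_xQ-\Delta\rho_x=T\rho_x+Q+\text{const}+O_1\big(E(x)+E(x')\big).$$
Since $(E(x)+E(x'))\mathcal M\le C\mathcal E$, we obtain
$$\int\phi\,(T\rho_x+Q)\,d\nu=2\mathcal V+O(\mathcal M\mathcal E).$$
The same holds with $x'$ in place of $x$. Averaging the two identities with weights $\alpha/T$ and $\alpha'/T$ gives $\int\phi Q\,d\nu=\mathcal V+O(\mathcal M\mathcal E)$. Consequently
$$\partial_\alpha(T\mathcal V)=\mathcal V-T\int\phi\rho_x\,d\nu=O(\mathcal M\mathcal E),$$
and likewise for $\partial_{\alpha'}$.

So $T\mathcal V$ changes by at most $C(\|\zeta\|+\mathcal E)\mathcal E$ along the segment. It starts at $\|\zeta\|^2$, and therefore $\big|\|\zeta\|-\|\zeta\|'\big|\le C\mathcal E$. By (4.4), Lemma 3.2 applies to the two linear maps. Taking $\zeta=\mathbf 1_y-\mathbf 1_{y_0}$, where $y_0$ minimizes $E$ on $Z\cap Z'$, proves (2). ∎

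### 4.2 Sets with small volume drop

**Proposition 4.3.** *There are $\eta,\epsilon_0>0$ and $M,C_1$, depending only on $n$, with the following property. Let $R\le1$, and let $Y\subset X$ be finite with $\operatorname{diam}Y\le\epsilon_0R$. Suppose that*
$$\Theta(y,R)-\Theta(y,d(y,y'))\le\eta\qquad\text{for all distinct }y,y'\in Y.$$
*Then $Y$ embeds into $\mathbb R^M$ with distortion at most $C_1$.*

**Proof.** We apply Lemma 3.1 with $r_0=\epsilon_0R$ and $u_a=u_{Y_a,r_k}$. Let $d_y$ be the distance from $y$ to $Y\setminus\{y\}$. Put $\epsilon_k(y)=CE(y,r_k)$ if $d_y\le3r_k$, and $\epsilon_k(y)=0$ otherwise.

If $Y_a\cap Y_b$ has at least two points, each of them has $d_y\le3r_k$, and hypothesis (2) follows from Proposition 4.2. Otherwise we can choose $\xi_{ab}$ so that $\delta_{ab}=0$.

By doubling,
$$E(y,r_k)\le r_k^{1/4}+C\sum_{i\ge0,\ 2^ir_k\le2}2^{-i/4}\mu(y,2^ir_k).$$
Sum over the $k$ with $d_y\le3r_k$. By (3.2), the terms with $16\cdot2^ir_k\le R$ contribute at most $C(\Theta(y,R)-\Theta(y,d_y))\le C\eta$. The other terms contribute at most $C\sum_k(r_k/R)^{1/4}$. Hence
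$$\sum_k\epsilon_k(y)\le C(\eta+\epsilon_0^{1/4}).$$
For small $\eta$ and $\epsilon_0$ this gives hypothesis (3). It also gives the smallness required in Proposition 4.2(1), and hence hypothesis (1). ∎

### 4.3 Proof of the main theorem

**Proof of Theorem 1.2.** By separability and a diagonal argument, we may assume that $A$ is finite. Let $d_0$ be its smallest nonzero distance. Fix a small $\epsilon=\epsilon(n)$, chosen after the constants of Proposition 4.3.

For integers $j\ge0$ define
$$\lambda_j(x)=\min\big\{1,\ \inf\{r+d(x,y):\ y\in X,\ r>0,\ \Theta(y,r)\ge j\eta\}\big\}.$$
These functions are $1$-Lipschitz and nondecreasing in $j$, and $\lambda_0=0$. By Bishop–Gromov, $\lambda_J=1$ on $A$ for some $J\le C(1+D+\log\frac1v)$.

If $t=r+d(x,y)<1$, doubling gives $\Theta(x,t/2)\ge\Theta(y,r)-C$. So there is $j_0=j_0(n)$ with
$$\lambda_{j-j_0}(x)\le\lambda_j(x)/2\qquad\text{whenever }j\ge j_0\text{ and }\lambda_j(x)<1.\tag{4.5}$$

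Consider $x,y\in A$ with $0<d=d(x,y)\le1$. After possibly exchanging the points, some $j\in\{1,\dots,J\}$ satisfies
$$\max\{\lambda_{j-1}(x),\lambda_{j-1}(y)\}\le\epsilon d<\lambda_j(x).\tag{4.6}$$

*Step 1: one map for each $j$.* We construct a $C$-Lipschitz map $H_j$ from $A$ into a Euclidean space of dimension at most $C$. It will satisfy $|H_j|\le C\lambda_j$, and $|H_j(x)-H_j(y)|\ge cd$ for all pairs as in (4.6).

For each $x\in A$ with $\lambda_{j-1}(x)<1$, choose $x^*$ and $r_x$ with
$$\Theta(x^*,r_x)\ge(j-1)\eta,\qquad r_x+d(x,x^*)\le\lambda_{j-1}(x)+\epsilon d_0 .$$
Go through these points in order of increasing $r_x$. Keep $x^*$ if its distance from all points kept earlier exceeds $r_x$. The resulting set $Y_j$ satisfies $\Theta(z,d(z,z'))\ge(j-1)\eta$ for distinct $z,z'\in Y_j$. Both points of a pair as in (4.6) lie within $2\epsilon d$ of $Y_j$.

Write $\lambda=\lambda_j$. Go through $A\cap\{\lambda>0\}$ in order of decreasing $\lambda$. Keep $a$ if $d(a,b)>\epsilon^2\lambda(b)$ for every $b$ kept earlier, and call the kept points *centers*. Every $x\in A$ with $\lambda(x)>0$ has a center $a$ with
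$$d(x,a)\le\epsilon^2\lambda(a),\qquad\lambda(x)\le\lambda(a)\le2\lambda(x).\tag{4.7}$$
By doubling, we can color the centers greedily in the same order, with boundedly many colors, so that distinct centers of equal color satisfy
$$d(a,b)>\epsilon^{-2}\min\{\lambda(a),\lambda(b)\}.\tag{4.8}$$
Since $\lambda$ is $1$-Lipschitz, the balls $B_a=B(a,4\epsilon\lambda(a))$ of any one color are disjoint.

For $z\in B_a$, the definition of $\lambda(a)$ gives $\Theta(z,\lambda(a)/2)<j\eta$. So Proposition 4.3 applies to $Y_j\cap B_a$ with $R=\lambda(a)/2$. Extending coordinatewise, we obtain a map $h_a:X\to\mathbb R^M$ with $h_a(a)=0$ that is noncontracting on $Y_j\cap B_a$. Its Lipschitz constant is at most $C_2=\sqrt M\,C_1$.

Put
$$\beta_a=\big(4\epsilon\lambda(a)-d(\cdot,a)\big)_+,\qquad k_a=\Big(\beta_a,\ \min\Big\{1,\frac{\beta_a}{\epsilon\lambda(a)}\Big\}h_a\Big).$$
Let $H_j$ have one block for each color, equal to the sum of the $k_a$ of that color. Then $H_j$ is $C$-Lipschitz and $|H_j|\le C\lambda$. For the lower bound, take a pair as in (4.6) and a center $a$ as in (4.7).

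Suppose first that $d\le\epsilon\lambda(x)$. Then $x$, $y$ and their nearest points in $Y_j$ lie in $B(a,3\epsilon\lambda(a))$, where the cutoff equals $1$. Therefore
$$|H_j(x)-H_j(y)|\ge|h_a(x)-h_a(y)|\ge(1-4\epsilon-4C_2\epsilon)d\ge d/2 .$$

Suppose next that $\epsilon\lambda(x)<d<\lambda(x)/\epsilon$. Then $\beta_a(x)-\beta_a(y)\ge\epsilon\lambda(a)/4$. If $y\in B_b$ for another center $b$ of the same color, then $d(a,b)\le2\lambda(a)/\epsilon$. In that case (4.8) gives $\lambda(b)\le2\epsilon\lambda(a)$, so $\beta_b(y)\le8\epsilon^2\lambda(a)$. In either case the first coordinate of this block changes by at least $\epsilon\lambda(a)/4\ge\epsilon^2d/4$.

*Step 2: combining the maps.* Fix a large $q=q(n)$, and then a large multiple $m_0=m_0(n)$ of $j_0$. Put $m'=mm_0$. For $0\le i<m'$ define
$$F_i=\sum_{1\le j\le J,\ j\equiv i\ (\mathrm{mod}\ m')}q^{-\lfloor j/m'\rfloor}H_j .$$
Each $F_i$ is $C$-Lipschitz.

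Take a pair as in (4.6), let $i\equiv j$, and divide $F_i(x)-F_i(y)$ by $q^{-\lfloor j/m'\rfloor}$. The term with index $j$ has norm at least $cd$. The terms with larger indices total at most $C\sum_{k\ge1}q^{-k}d$. By (4.5) and the bound $|H_l|\le C\lambda_l$, the terms with smaller indices total at most $C\sum_{k\ge1}q^k2^{-km_0/j_0}d$. Our choices make both sums less than $cd/4$.

Thus $F=(F_0,\dots,F_{m'-1})$ is $C\sqrt m$-Lipschitz and has at most $Cm$ coordinates. For $d(x,y)\le1$ it satisfies
$$|F(x)-F(y)|\ge c\,q^{-J/m'}d(x,y)\ge c\,e^{-CD}v^{C/m}d(x,y).$$

*Step 3: distant pairs.* Take a $1/10$-net of $A$. It has $N_0\le Ce^{CD}$ points. Color it with boundedly many colors so that points of equal color are more than $1/2$ apart. Assign distinct $N_0$-th roots of unity $\tau_a\in\mathbb C$ to its points. For each color, append to $F$ the $C$-Lipschitz coordinate
$$\sum_a\min\{1,(2-10\,d(\cdot,a))_+\}\,\tau_a .$$
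If $d(x,y)>1$, one of these coordinates equals some $\tau_a$ at $x$. At $y$ it equals $0$ or $t\tau_b$, with $b\ne a$ and $0\le t\le1$. The two values differ by at least $1/N_0\ge ce^{-CD}d(x,y)$. This completes the proof. ∎

## 5 Appendix: the linear splitting estimate

**Proof of Proposition 4.1.** Write $E=E(x,r)+E(y,r)$ and $E_R=ER^{1/4}$. Put
$$\rho=\rho_x,\qquad V=V_x,\qquad w=\rho_y-\rho_x,\qquad f=|\nabla w|^2,\qquad u_t=P_tw.$$
By (4.1), $Vw=w-f/2$. All scales satisfy $1\le R\le C/\kappa$. We abbreviate $O_R$ and $O_R^\infty$ to $O$ and $O^\infty$.

We have $w=O^\infty(R)$ and $\Delta w=O(E_R)$. For $t$ comparable to $R^2$, (H3) gives
$$u_t=O^\infty(R),\qquad\nabla u_t=O^\infty(1),\qquad\Delta u_t=O^\infty(1/R).$$
The difference $g=u_t-w=\int_0^tP_\tau\Delta w\,d\tau$ satisfies
$$g=O(E_RR^2),\qquad\nabla g=O(E_RR),\qquad\Delta g=O(E_R),\qquad g=O^\infty(R).\tag{5.1}$$
The identity $\int|\nabla g|^2d\nu_L=\int g\,(L^{-2}Vg-\Delta g)\,d\nu_L$ then gives $|\nabla g|^2=O(E_RR)$. Hence
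$$f=|\nabla u_t|^2+O(E_RR).\tag{5.2}$$
The same argument with $\Delta w=O(1)$ gives $f=O(R)$.

Let $R_0\ge1$ be a constant to be fixed at the end. Until then, no implied constant depends on it. If $R_0>1/\kappa$, then $E\ge R_0^{-1/4}$ and the proposition follows from $f=O_1(1)$. Otherwise put
$$S=E+\sup_{R_0\le R\le1/\kappa}R^{-5/4}\inf_{\gamma\in\mathbb R}\|f-\gamma\|_R<\infty .$$
For $R\ge R_0$, the mean $\gamma=\int f\,d\nu_R$ lies in $[0,CR]$, and
$$f=\gamma+O(SR^{5/4}).\tag{5.3}$$
At scales above $1/\kappa$ this uses $f=O(R)$ and $E\ge\kappa^{1/4}$. We will show that $S\le CE$.

*Step 1: $w$ stays nearly harmonic at large scales.* Let $t=R^2$. The exponential factor in (R3) is $1+O(E_R)$. Write $P_t\rho=\rho+nt+\varphi$ and $\Delta P_t\rho=n+\psi$. By (3.3) and (H2),
$$\varphi=O(E_RR^2),\qquad\nabla\varphi=O(E_RR),\qquad\psi=O(E_R).$$
Expanding (R3) and discarding two negative squares gives
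$$0\le\mathcal G_t(\rho)\le2\varphi-2V\varphi-4t\psi+O(E_RR^2)=O(ER^{9/4}).$$
By (5.2) and (5.3),
$$0\le\mathcal G_t(w)\le P_tf-|\nabla u_t|^2+O(E_RR)=O(SR^{5/4}).$$
Cauchy–Schwarz for the nonnegative form $\mathcal G_t$ therefore gives $\mathcal G_t(\rho,w)=O(\sqrt{ES}\,R^{7/4})$. On the other hand, direct expansion and $Vw=w-f/2$ give
$$\mathcal G_t(\rho,w)=u_t-\tfrac12P_tf-Vu_t-2t\Delta u_t+O(E_RR).$$
Thus $g=u_{R^2}-w$ satisfies
$$R\partial_Rg+Vg-g=\tfrac12(f-P_tf)+O(\sqrt{ES}\,R^{7/4})=O\big(SR^{5/4}+\sqrt{ES}\,R^{7/4}\big).$$

Apply (3.5) to $|g|$ with $L=\Lambda R$. Since $g=O^\infty(R)$, the last term of (3.5) is $O(E_RR)$. We obtain
$$R\partial_R\big(R^{-1}\|g\|_{\Lambda R}\big)\le C(n,\Lambda)\big(SR^{1/4}+\sqrt{ES}\,R^{3/4}\big).$$
Integrate from $R_0$, using (5.1) for the initial value. With
$$\mathcal A=\mathcal A(R)=ER_0^{5/4}+SR^{1/4}+\sqrt{ES}\,R^{3/4},$$
this gives
$$u_t-w=O(R\mathcal A)\qquad(R\ge R_0,\ R^2\le t\le CR^2).\tag{5.4}$$

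For $t,t'\in[2R^2,CR^2]$, write $u_t-u_{t'}=P_{R^2}(u_{t-R^2}-u_{t'-R^2})$. By (H3), the gradient of this difference is $O(\mathcal A)$ and its Laplacian is $O(\mathcal A/R)$. The mean of $\Delta u_{t'}$ over $t'\in[2R^2,3R^2]$ is $(u_{3R^2}-u_{2R^2})/R^2=O(\mathcal A/R)$. Therefore
$$|\nabla u_t|^2-|\nabla u_{t'}|^2=O(\mathcal A),\qquad\Delta u_t=O(\mathcal A/R).\tag{5.5}$$

*Step 2: the energy density is nearly harmonic.* Let $u=u_{2R^2}$ and $F_R=|\nabla u|^2=O^\infty(1)$. We claim that
$$P_\tau F_R=F_R+O(\mathcal A)\qquad(0\le\tau\le3R^2).\tag{5.6}$$
By (R3) and (5.5), the negative part of $P_\tau F_R-F_R$ is $O(\mathcal A)$. So it suffices to bound its integral against $\nu_{\Lambda R}$ by $C(n,\Lambda)\mathcal A$.

Put $L(\sigma)^2=(\Lambda R)^2+2\sigma$. By (3.4) and (3.5),
$$\frac d{d\sigma}\int P_{\tau-\sigma}F_R\,d\nu_{L(\sigma)}=O(E_R/R^2).$$
It therefore suffices to show that $\int F_R\,d\nu_L$ varies by $O(\mathcal A)$ over $L\in[\Lambda R,3\Lambda R]$.

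Let $\tilde w=w-\gamma/2$ and $\tilde u=u-\gamma/2$. Both are $O^\infty(R)$. Put $I(L)=\int\tilde w^2d\nu_L$. By (5.3),
$$V(\tilde w^2)=2\tilde w^2-\tilde w(f-\gamma)=2\tilde w^2+O(R^2\mathcal A).$$
Hence (3.5) gives $LI'=2I+O(R^2\mathcal A)$, so $I/L^2$ varies by $O(\mathcal A)$.

By (5.5), $F_R=\frac12\Delta(\tilde u^2)+O(\mathcal A)$. By (5.4), the function $\tilde u^2-\tilde w^2$ is $O(R^2\mathcal A)$, and it is also $O^\infty(R^2)$. Using both identities in (3.4), we get
$$\int F_R\,d\nu_L=\frac1{2L^2}\int V(\tilde u^2)\,d\nu_L+O(\mathcal A)=\frac1{2L^2}\int V(\tilde w^2)\,d\nu_L+O(\mathcal A)=\frac{I(L)}{L^2}+O(\mathcal A).$$
This proves (5.6).

*Step 3: a Liouville argument.* Put $\bar F_R=P_{R^2}F_R$. By (5.5) and (5.6),
$$\bar F_{2R}-\bar F_R=P_{R^2}\big(P_{3R^2}F_{2R}-F_R\big)=P_{R^2}\big(O(\mathcal A)\big).$$
By (H3), the gradient of this difference is $O^\infty(\mathcal A/R)$.

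Fix $R\in[R_0,1/\kappa]$, and apply this at each scale $2^iR\le1/\kappa$. Integrating along geodesics from $x$ gives
$$\bar F_{2^{i+1}R}-\bar F_{2^iR}=\text{const}+O_R\big(2^{-i}\mathcal A(2^iR)\big).$$
At the first scale $R'=2^iR$ above $1/\kappa$, we have $\nabla\bar F_{R'}=O_{R'}^\infty(\kappa)$. Thus $\bar F_{R'}=\text{const}+O_R(\kappa R)$.

The powers of $R$ in $\mathcal A(R)$ are less than $1$, so these errors sum to $O_R(\mathcal A(R))$. Together with (5.6) and (5.2), this yields
$$\inf_\gamma\|f-\gamma\|_R\le C\big(ER^{5/4}+\mathcal A(R)\big).$$
Dividing by $R^{5/4}$ and taking the supremum, we find
$$S\le C\big(E+S/R_0+\sqrt{ES}\big),$$
where $C$ does not depend on $R_0$. Fix $R_0=\max\{1,2C\}$. Then $S\le C'E$, and (5.3) at $R=R_0$ proves the proposition. ∎
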